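\documentclass{article}
\usepackage{amsmath,amsthm,enumerate,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Le}{Lemma}
\newtheorem{De}{Definition}
\newtheorem{Co}{Corollary}
\newtheorem{Rm}{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Squares of eigenfunctions and the infinitesimal spectral rigidity of generic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected Riemannian manifold of dimension $d\geq2$ and let $\psi_j$ be the eigenfunctions of $-\Delta+V$. The linearised inverse spectral problem asks for the smooth functions which are orthogonal to every $\psi_j^2$. We prove that, for every metric and for a residual set of smooth potentials $V$, these are exactly the derivatives of $V$ along Killing fields. Consequently a generic potential has no non-trivial analytic isospectral deformation. Nothing is assumed about the geodesic flow. The statement is false for $d=1$.

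The proof rests on the Dyson-Phillips expansion of the heat trace. Its cubic term has a threshold, located at the squared circumradius of a triangle of frequencies, which the quadratic term does not reach. We use this threshold to construct arbitrarily small perturbations of $V$ for which a combination of the $\psi_j^2$ approximates a prescribed distribution supported at one point.
\end{abstract}

\newpage

\section{Introduction}
The Schr\"odinger operator
\[
   H_V=-\Delta+V \qquad\qquad \big(V\in C^\infty(M;\R)\big),
\]
on a closed connected Riemannian manifold $M$ of dimension $d$, has eigenvalues $\lambda_1(V)\leq\lambda_2(V)\leq\ldots$ and real normalised eigenfunctions $\psi_j$. For a residual set of potentials all the eigenvalues are simple \cite{Albert,Uhlenbeck}. The derivative of $\lambda_j$ in the direction $X$ is then $\int X\psi_j^2$, so the infinitesimal isospectral deformations of $V$ are the solutions of
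\begin{equation}\label{eq:lin}
   \int_M X\psi_j^2=0\qquad\qquad\forall j\in\mathbb{N}.
\end{equation}
Every Killing field $Y$ gives a solution $X=YV$. We call $V$ \emph{infinitesimally rigid} if there are no other smooth solutions. When $M$ has no Killing fields, this means that the squares of the eigenfunctions are complete in the space of distributions.

For $d=1$ the study of \eqref{eq:lin} goes back to Borg \cite{Borg}. A generic potential on the circle is far from rigid, because the Korteweg-de Vries flows preserve the spectrum \cite{MT}. For $d\geq2$ much less is known. The difficulties of the linearised problem are described, in the case of metrics, in \cite[\S1.1]{Zelditch}. See also \cite{DH}. The positive results of which we are aware all require a special geodesic flow. Guillemin and Kazhdan \cite{GK} treated negatively curved surfaces with simple length spectrum. Their method now covers Anosov manifolds, still under a hypothesis on the length spectrum \cite{CS,DS,DF}. Eskin, Ralston and Trubowitz \cite{ERT} treated classes of analytic potentials on flat tori with generic lattices. Completeness of squares in a radial setting appears in \cite{HIK}. On a general manifold some potentials have to be excluded, as products with a circle and the examples of \cite{DG} show. Generic linear independence of the squares, as opposed to their completeness, is proved in \cite{PS,Nersesyan}.

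In this paper we solve the linearised problem for generic potentials and an arbitrary metric. In Section~\ref{sec:rigid} (Theorem~\ref{Th:main}) we show that \emph{on every closed connected Riemannian manifold of dimension $d\geq2$, the infinitesimally rigid potentials form a residual subset of $C^\infty(M;\R)$}. The metric is fixed and is never perturbed. Thus the theorem applies to spheres, to arithmetic hyperbolic manifolds, whose length spectrum has high multiplicities, and to metrics about whose closed geodesics nothing is known. It follows that finitely many eigenvalues give local coordinates on any finite-dimensional family transversal to the isometries (Corollary~\ref{Co:finite}), and that analytic isospectral deformations of a generic potential are trivial (Corollary~\ref{Co:analytic}). We do not prove that a generic potential is determined by its spectrum among all potentials.

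Closed geodesics play no part in the argument. The gradient of the spectral invariant $V\mapsto\Tr f(h^2H_V)$ is a combination of the $\psi_j^2$. We choose $f$, and a small perturbation of $V$ oscillating at frequency $1/h$, in such a way that the oscillating part of this gradient cancels. What remains is, after normalisation, close to a distribution of order three supported at one point. Pairing it with $X$ gives differential equations for $X$, and these turn out to imply the Killing equation.

In Section~\ref{sec:dyson} we expand $\Tr f(h^2H_V+w)$ in powers of $w$. We estimate the Dyson-Phillips expansion term by term in Schatten-von Neumann norms, a technique for which we refer to \cite{GG} and \cite{Boulton}. The quadratic term was used in \cite{SZ,Smith} to read the regularity of $V$ from the heat trace. We also need the cubic term, and in particular the singularity known in physics as the anomalous threshold of the triangle diagram \cite{KSW}.

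In Section~\ref{sec:spots} we construct concentrated approximate critical points of the sum of these two terms. In Section~\ref{sec:rigid} we couple finitely many of them and balance the forces. The reduction to finite dimensions is in the spirit of \cite{FW}, and the balancing is in the spirit of \cite{Kapouleas}. The final passage from jets to Killing fields is a classical argument on the frame bundle, \emph{cf.} \cite{Singer}. We use the semiclassical calculus of \cite{Zworski} freely.

\section{Traces of Gibbs semigroups and their expansion}\label{sec:dyson}

From now on $d\geq2$, functions on $M$ are real and $h>0$ is small. We write
\[
   \langle w,w'\rangle=h^{-d}\int_Mww'.
\]
An estimate involving $\kappa$ is asserted for every $\kappa>0$. For a fixed smooth $X$, a dot denotes the derivative at $\tau=0$ when $V$ is replaced by $V+\tau X$.

Let $g\in C_c^\infty(\R)$ be real and put $t=1+\ci\sigma$. There is a Schwartz function $\tilde g$ with $g(E)=\int\e^{-tE}\tilde g(\sigma)\dd\sigma$. Set
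\[
   f(E)=\int_\R(4\pi t)^{d/2}\e^{-tE}\tilde g(\sigma)\dd\sigma
   \qquad\text{and}\qquad T^g(w)=\Tr f(h^2H_V+w).
\]
The function $f$ is real, and all its derivatives are $O(\e^{-E})$. Let $T_k^g$ be the symmetric $k$-linear form given by the $k$th derivative of $T^g$ at $w=0$. We often omit $g$. Note that
\begin{equation}\label{eq:dot}
   \dot T_k(w_1,\ldots,w_k)=T_{k+1}(w_1,\ldots,w_k,h^2X).
\end{equation}
Define $Q$ and $\mathsf C$ by
\[
   T_2(w_1,w_2)=\langle Qw_1,w_2\rangle,\qquad
   T_3(w_1,w_2,w_3)=\langle\mathsf C(w_1,w_2),w_3\rangle.
\]
The estimates of this section are uniform for $g$ in bounded subsets of $C_c^\infty(\R)$.

\begin{Le}\label{Le:dyson}
Each derivative of $T$ is $O(h^{-d})$ on the unit ball of $L^\infty(M)$. Moreover, with $P=h^2H_V$ and $\Sigma_k=\{s_i\geq0,\ s_1+\ldots+s_k=1\}$,
\begin{equation}\label{eq:dyson}
   T_k(w,\ldots,w)=(k-1)!\int_\R\int_{\Sigma_k}(4\pi t)^{d/2}(-t)^k
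   \Tr\big(w\e^{-ts_1P}\cdots w\e^{-ts_kP}\big)\tilde g(\sigma)\dd s\dd\sigma,
\end{equation}
where $\mathrm{d}s=\mathrm{d}s_1\cdots\mathrm{d}s_{k-1}$.
\end{Le}
\begin{proof}
Let $\|w_0\|_\infty\leq1$. The Schatten-von Neumann norms of the semigroup are
\[
   \|\e^{-ts(P+w_0)}\|_{1/s}=\big(\Tr\e^{-(P+w_0)}\big)^s\leq(Ch^{-d})^s.
\]
By H\"older's inequality, the $k$th term of the Dyson-Phillips expansion of $\e^{-t(P+w_0+w)}$ has trace norm at most $Ch^{-d}|t|^k\|w\|_\infty^k/k!$. Since $\tilde g$ decays rapidly, this gives the first claim. Formula \eqref{eq:dyson} follows from the cyclicity of the trace.
\end{proof}

Recall the Minakshisundaram-Pleijel expansion \cite[Chapter~2]{BGV},
\begin{equation}\label{eq:heat}
   \e^{-zH_V}(x,x')\sim(4\pi z)^{-d/2}\e^{-r^2/4z}\sum_{j\geq0}z^ja_j(x,x'),
   \qquad r=\operatorname{dist}(x,x').
\end{equation}
The $a_j$ are smooth and supported near the diagonal, and $a_0(x,x)=1$. We use \eqref{eq:heat} for $z=h^2ts$ with $0<s\leq1$. Then $|\e^{-r^2/4z}|=\e^{-r^2/(4|z||t|)}$, and $\e^{-zH_V}$ is uniformly bounded on each Sobolev space. So the usual proof by Duhamel's formula applies along the ray through $z$. In any $C^k$ norm, the remainder after sufficiently many terms is bounded by any prescribed power of $|z|$, times some power of $|t|$. Powers of $|t|$ are absorbed by $\tilde g$. The expansion can be differentiated in $\tau$. Those derived from it below can also be differentiated with respect to the base points and frames involved.

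\begin{De}
Let $e$ be an orthonormal frame at $x\in M$, and use the coordinates $y\mapsto\exp_x(hey)$ on a fixed small ball. A \emph{packet} at $e$ is a family of smooth functions which is $O(h^\infty)$ away from $x$, and which has an expansion $\sum_{j\geq0}h^jw^j(y)$ in the Schwartz seminorms. Its \emph{frequencies} are the points in the supports of the Fourier transforms $\hat w^j$.
\end{De}

A change of frame, or a displacement of $x$ by $O(h)$, acts on the coefficients by a rigid motion and by differential operators with polynomial coefficients. So it preserves packets and the lengths of their frequencies.

In normal coordinates, give weight $k$ to the Taylor coefficients of order $k$ of the metric, and weight $k+2$ to those of $V$. No non-zero coefficient has weight one. We call an expansion \emph{natural} if the coefficient of $h^j$ is a universal $O(d)$-equivariant polynomial of weight $j$ in these quantities.

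For $\xi_1+\xi_2+\xi_3=0$ and $s\in\Sigma_3$, let
\[
   \mathcal V(s,\xi)=s_2s_3|\xi_1|^2+s_3s_1|\xi_2|^2+s_1s_2|\xi_3|^2.
\]

\begin{Le}\label{Le:local}
\begin{enumerate}[(a)]
\item The map $\mathsf C$ sends pairs of packets to packets and has a natural expansion. For Schwartz functions $w_i(y)$, the coefficient of $h^j$ in $T_3(w_1,w_2,w_3)$ is a finite sum of terms
\begin{equation}\label{eq:cubic}
   \iint\prod_{i=1}^3\partial^{\gamma_i}\hat w_i(\xi_i)
   \left[\int_{\Sigma_3}p(s,\xi)\,g^{(l)}(\mathcal V(s,\xi))\dd s\right]
   \frac{\mathrm{d}\xi_1\mathrm{d}\xi_2}{(2\pi)^{2d}},
\end{equation}
where $l\geq0$ and the polynomials $p$ do not depend on $g$. For $j=0$ there is one term, with $\gamma_i=0$ and with bracket
$\mathsf c(\xi)=2\int_{\Sigma_3}g'''(\mathcal V)\dd s$.
\item If $N\geq d$ and $g=O(E^{N+2})$ at $0$, then $T_1(w)$ and $\dot T_1(w)$ are $O(h^N)\|w\|_\infty$.
\item If $w_1$ is a packet at $x$ and $w_k$ vanishes within distance $\sqrt h$ of $x$, then $T_k(w_1,\ldots,w_k)=O(h^\infty)\|w_2\|_\infty\cdots\|w_k\|_\infty$.
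\end{enumerate}
\end{Le}
\begin{proof}
Expand \eqref{eq:heat} by Taylor's formula in the coordinates $y$. This gives a natural expansion
\[
   \e^{-tsP}\sim\sum_jh^jD_j\,\e^{ts\Delta_y},\qquad D_0=1,
\]
where $D_j$ is a combination of monomials $y^\gamma(ts)^k\partial_y^{\gamma'}$ with $|\gamma'|\leq2k$. The kernel of the $n$th remainder is bounded by
\[
   Ch^n|t|^C(1+|y|)^Cs^{-d/2}\e^{-|y-y'|^2/(Cs|t|^2)},
\]
up to a negligible error. The same holds for its derivatives along simultaneous translations of $y$ and $y'$. Insert this in \eqref{eq:dyson}. One of the $s_i$ is at least $1/3$, and the other two kernels are integrable uniformly in $s$. Hence $\mathsf C(w_1,w_2)$ has an expansion in the Schwartz seminorms.

To compute the coefficients, absorb the powers of $y$ into the $w_i$ and take Fourier transforms. Let $o_1,o_2,o_3$ be the vertices of the triangle with sides $\xi_i$, and let $\bar o=\sum s_io_i$. Then
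\begin{equation}\label{eq:variance}
   \sum s_i|\zeta-o_i|^2=|\zeta-\bar o|^2+\mathcal V(s,\xi)\qquad\forall\zeta\in\R^d.
\end{equation}
The Gaussian integral in the momentum $\zeta$ cancels the factor $(4\pi t)^{d/2}$. It leaves $\e^{-t\mathcal V}$ times a polynomial in $(t,s,\xi)$. Integration in $\sigma$ gives (a).

By \eqref{eq:heat} on the diagonal, $T_1(w)\sim\sum_j(-h^2)^jg^{(j+1)}(0)\langle a_j,w\rangle$, which gives (b). Part (c) follows from the Gaussian decay of the kernels for $|\sigma|\leq h^{-1/4}$, and from the decay of $\tilde g$ elsewhere.
\end{proof}

Denote by $R$ and $A$ the circumradius and the area of the triangle with sides $\xi_i$. The next lemma isolates the threshold mentioned in the introduction.

\begin{Le}\label{Le:threshold}
Let $g=G^{(N)}$ with $G\in C_c^\infty(0.27,\infty)$. Let $|\xi_i|\leq1.03$ and $\deg p\leq N-1$. If the triangle is not acute, the bracket in \eqref{eq:cubic} vanishes. If it is acute, the bracket is a combination of $G$ and its derivatives at $R^2$, and
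\[
   \mathsf c(\xi)=\pi g''(R^2)/A.
\]
\end{Le}
\begin{proof}
On $\partial\Sigma_3$ we have $\mathcal V\leq\max|\xi_i|^2/4<0.27$. If the triangle is not acute, the maximum of $\mathcal V$ is attained on $\partial\Sigma_3$, so the integrand vanishes. If it is acute, with circumcentre $o$, then \eqref{eq:variance} gives $\mathcal V=R^2-|\bar o-o|^2$. Take $\bar o$ as the variable of integration, so that $\mathrm{d}s=\mathrm{d}\bar o/(2A)$. The integrand is supported in a disc about $o$ which lies inside the triangle. In polar coordinates the bracket becomes a combination of the integrals
\[
   \int_0^\infty u^kg^{(l)}(R^2-u)\dd u=k!\,G^{(N+l-k-1)}(R^2),\qquad 2k\leq\deg p.
\]
The case $p=2$, $l=3$ gives $\mathsf c$.
\end{proof}

We turn to the quadratic term. Put
\begin{equation}\label{eq:abel}
   q_g(\mu)=\int_0^1g''\big(s(1-s)\mu\big)\dd s
   =\frac{2}{\sqrt\mu}\int_0^{\mu/4}\frac{g''(E)}{\sqrt{\mu-4E}}\dd E.
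\end{equation}
By Abel's inversion formula, any smooth $q$ equals $q_g$ on a given interval $[0,\mu_1]$, provided that on $[0,\mu_1/4]$ we take
\begin{equation}\label{eq:abelinv}
   g(0)=0,\qquad g'(E)=\frac{2E}{\pi}\int_0^1q(4Es)\sqrt{\frac{s}{1-s}}\dd s.
\end{equation}

\begin{Le}\label{Le:quadratic}
There are differential operators $D_{ik}$ of order at most $k$, independent of $h$ and $g$, with $D_{00}=1$ and with the following property. For a smooth function $q$ on $(0,\infty)$, consider the formal series
\[
   \mathbf Q[q]=\sum_{i,k\geq0}h^{2i+2k}D_{ik}
   \Big[\partial_\mu^k\big(4\partial_\mu+2\mu^{-1}\big)^iq\Big](-h^2\Delta).
\]
If $g=O(E^{N+2})$ at $0$, then $Q$ differs from the sum of the terms of $\mathbf Q[q_g]$ with $2i+k\leq2N$ by $O(h^{2N+1})$, as an operator on $L^2$ and on $L^\infty$.
\end{Le}
\begin{proof}
Let $z=h^2t$ and $\zeta=zs(1-s)$. By \eqref{eq:heat}, the product of the kernels at the times $zs$ and $z(1-s)$ has an expansion
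\[
   (4\pi z)^{-d/2}(4\pi\zeta)^{-d/2}\e^{-r^2/4\zeta}\sum_{i,j}z^i\zeta^jA_{ij}(x,x').
\]
Here we use that a symmetric polynomial in the two times is a polynomial in their sum $z$ and their product $z\zeta$.

Next, for smooth $A_0$ the kernel $(4\pi\zeta)^{-d/2}\e^{-r^2/4\zeta}A_0(x,x')$ has an expansion $\sum_k\zeta^kD_k\e^{\zeta\Delta}$, where $D_k$ has order at most $k$ and $D_0=A_0(x,x)$. To see this, assign degree one to $x-x'$ and degree two to $\zeta$. The kernel of $\zeta^j(\zeta\partial_x)^\gamma\e^{\zeta\Delta}$ is the Gaussian times an amplitude whose lowest part is $\zeta^j$ times a Hermite polynomial of degree $|\gamma|$. These lowest parts span all polynomials in $(x-x',\zeta)$, so the amplitude can be removed one degree at a time. An amplitude of degree $n$ gives an operator of norm $O(|\zeta|^{n/2}|t|^C)$.

Finally, $\zeta^k\e^{\zeta\Delta}$ is the value of $(-h^2\partial_\mu)^k\e^{-ts(1-s)\mu}$ at $\mu=-h^2\Delta$. Integrating in $s$ and $\sigma$ gives the terms
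\[
   h^{2i+2k}D_{ik}\big[\partial_\mu^kq_{g^{(i)}}\big](-h^2\Delta)=O(h^{2i+k}).
\]
By \eqref{eq:abel}, $q_{g'}=(4\partial_\mu+2\mu^{-1})q_g$ whenever $g''(0)=0$. This completes the proof.
\end{proof}

Thus $\mathbf Q[q]$ is a semiclassical pseudodifferential operator with principal symbol $q(|\xi|^2)$. Each term of its symbol involves only derivatives of $q$ at the point $|\xi|^2$. It is natural, real and formally symmetric, since $Q$ is and since \eqref{eq:abelinv} allows any $q$. We shall have to invert it when $q$ varies over many orders of magnitude.

\begin{Le}\label{Le:inverse}
Let $0\leq\chi\in C_c^\infty(0,\infty)$ satisfy $|\chi^{(k)}|\leq C_{k,\kappa}\chi^{1-\kappa}$ for all $k$. For $0<\eta<1$, let $K_\eta$ be the formal inverse of $\mathbf Q[1/(\chi+\eta)]$. On compact subsets of $\{\xi\neq0\}$, each coefficient of the symbol of $K_\eta$ converges in $C^\infty$ as $\eta\to0$, with error $O(\eta^{1-\kappa})$. The limits and all their derivatives are $O(\chi^{1-\kappa})$. The same is true for $\dot K_\eta$.
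\end{Le}
\begin{proof}
By the recursion for a parametrix, the coefficients and their derivatives are finite sums of smooth functions independent of $\eta$, multiplied by
\[
   (\chi+\eta)^{1-l}\chi^{(k_1)}\cdots\chi^{(k_l)},\qquad l\geq0,\quad k_i\geq1.
\]
For $l=0$ the claims are clear. For $l\geq1$ this product is $O(\chi^{1-\kappa})$. It differs from its value at $\eta=0$ by at most $C\min(\eta\chi^{-\kappa},\chi^{1-\kappa})\leq C\eta^{1-\kappa}$.
\end{proof}

We denote by $K[\chi]$ a real symmetric operator with the limiting symbol. It has a natural expansion, with leading term $\chi(-\Delta_y)$.

\section{Concentrated critical points of the cubic approximation}\label{sec:spots}

If $Q$ is replaced by $\varepsilon K^{-1}$, the quadratic and cubic terms of $T(\varepsilon v)$ both have size $\varepsilon^3$. To avoid inverting $K$ we introduce a dual variable and consider
\begin{equation}\label{eq:lagr}
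   \mathcal L(v,\phi)=\tfrac16T_3^g(v,v,v)+\langle\phi,v\rangle-\tfrac12\langle K\phi,\phi\rangle.
\end{equation}
Its gradient is
\[
   \nabla\mathcal L=\big(\phi+\tfrac12\mathsf C(v,v),\ v-K\phi\big).
\]
We first solve $\nabla\mathcal L=0$ at leading order, on $\R^d$.

Fix $\vartheta\neq0$ and a small $\delta>0$. Suppose that $g''(E)=-\e^{\vartheta E}$ near $E=1/3$, and that Lemma~\ref{Le:threshold} applies. Then $\mathsf c=-\pi\e^{\vartheta R^2}/A$ for triangles with sides close to $1$. Let $b(u)=\e^{-1/(1-u^2)}$ for $|u|<1$ and $b(u)=0$ otherwise. Define
\[
   \hat v^0(\xi)=b\Big(\frac{|\xi|-1}{\delta}\Big),\qquad
   F(|\xi|^2)=\frac12\int|\mathsf c|\,\hat v^0(\xi')\hat v^0(\xi-\xi')\frac{\mathrm{d}\xi'}{(2\pi)^d}.
\]
The function $F$ is smooth and positive near the shell $\{||\xi|-1|\leq\delta\}$. Put
\[
   \chi(|\xi|^2)=\hat v^0(\xi)/F(|\xi|^2).
\]
This function satisfies the hypothesis of Lemma~\ref{Le:inverse}. Let $K=K[\chi]$, and let $K_0$ and $\mathsf C_0$ be the leading terms of $K$ and $\mathsf C$. Then $\Psi^0=(v^0,-\frac12\mathsf C_0(v^0,v^0))$ is a critical point at leading order. Let $B=\mathsf C_0(v^0,\cdot)$ and, with $\mu=|\xi|^2$, let
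\begin{equation}\label{eq:alpha}
   \alpha=-\int\Big(\frac\vartheta3\chi+2\chi'-\frac\chi\mu\Big)F^2\frac{\mathrm{d}\xi}{(2\pi)^d}.
\end{equation}

\begin{Le}\label{Le:model}
There exist $\vartheta\neq0$ and arbitrarily small $\delta>0$ such that $\alpha\neq0$ and the kernel of $1+K_0B$ in $L^2(\R^d)$ is spanned by $\partial_1v^0,\ldots,\partial_dv^0$.
\end{Le}
\begin{proof}
In the integral defining $F$, use the lengths $r'=|\xi'|$ and $r''=|\xi-\xi'|$ as coordinates. This gives
\[
   F(\mu)=\iint\e^{\vartheta R^2}W(\mu,r',r'')\,
   b\Big(\frac{r'-1}\delta\Big)b\Big(\frac{r''-1}\delta\Big)\dd r'\mathrm{d}r'',
\]
where $W$ is positive and analytic near $(1,1,1)$, and independent of $\vartheta$ and $\delta$. The function $R^2$ is symmetric and homogeneous of degree one in the squared sides. Hence $\partial_\mu R^2=1/9$ at the unit equilateral triangle. So on the shell, $F'/F$ tends to $\vartheta/9$ plus a constant as $\delta\to0$. An integration by parts in \eqref{eq:alpha} yields
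\[
   \alpha=\int\Big(-\frac\vartheta3+\frac{4F'}F+\frac{d-1}\mu\Big)\chi F^2\frac{\mathrm{d}\xi}{(2\pi)^d}.
\]
The bracket tends uniformly to $\vartheta/9$ plus a constant depending only on $d$. Fix $\vartheta\neq0$ for which this limit is not zero. Then $\alpha\neq0$ for all small $\delta$.

Let $w$ belong to the kernel. Then $\hat w=\psi\hat v^0$, where $\psi$ is smooth on the closed shell. The equation reads
\begin{equation}\label{eq:kernel}
   \psi(\xi)=\mathbb E_\xi\big[\psi(\xi')+\psi(\xi-\xi')\big]=2\,\mathbb E_\xi\big[\psi(\xi')\big].
\end{equation}
Here $\mathbb E_\xi$ is the average in $\xi'$ with density proportional to $|\mathsf c|\hat v^0(\xi')\hat v^0(\xi-\xi')$. We treat odd and even $\psi$ separately.

Let $\psi$ be odd. Give the set of triangles the symmetric measure with density $|\mathsf c|\prod\hat v^0(\xi_i)$, and put $S=\sum\psi(\xi_i)$. By \eqref{eq:kernel}, $S$ is orthogonal to $\psi(\xi_1)$. By symmetry it is orthogonal to itself, so $S=0$. Differentiating in $\xi_1$ and $\xi_2$ shows that the Hessian of $\psi$ vanishes on the open shell. The shell is connected, so $\psi$ is linear. This gives the derivatives of $v^0$.

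For even $\psi$, decompose in spherical harmonics of even degree $l$. In the variable $u=(|\xi|-1)/\delta$, the right hand side of \eqref{eq:kernel} is a compact operator on $C[-1,1]$ which is analytic in $\delta$. By the Funk-Hecke formula, at $\delta=0$ it has rank one and trace $2P_l(1/2)$. Here $P_l$ is the zonal polynomial with $P_l(1)=1$.

We claim that $P_l(1/2)\neq1/2$. This is clear for $l=0$. For $d=2$, $P_l(1/2)=\cos(l\pi/3)\in\{1,-1/2\}$. For $d\geq3$, $P_2(1/2)=(d-4)/(4d-4)<1/4$. For $d\geq3$ and $l\geq4$, Laplace's formula expresses $P_l(1/2)$ as the mean of $(\frac12+\ci\frac{\sqrt3}2\omega_1)^l$ over $\omega\in S^{d-2}$. The means of $\omega_1^2$ and $\omega_1^4$ are at most $1/2$ and $3/8$. Therefore
\[
   |P_l(1/2)|\leq\operatorname{mean}\Big(\frac14+\frac34\omega_1^2\Big)^2\leq\frac{59}{128},
\]
and the claim follows. By the analytic Fredholm theorem, \eqref{eq:kernel} has a non-zero even solution for at most countably many $\delta$.
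\end{proof}

The Hessian at $\Psi^0$ is the symmetric operator
\[
   \mathsf H(w,w')=(Bw+w',\ w-K_0w').
\]
Eliminating $w'$ reduces it to $1+K_0B$. In Fourier variables, $K_0B$ has a smooth compactly supported kernel. Hence $\ker\mathsf H$ is spanned by the $\partial_i\Psi^0$, and $\mathsf H\Psi=\Xi$ has a Schwartz solution for every Schwartz $\Xi$ orthogonal to this kernel.

We shall use finitely many rescaled copies of $\Psi^0$, and we now fix their positions and frequencies. Let $m=\binom{d+2}2+2$. For $1\leq i,k\leq m$ choose $z_i,y_k\in\R^d$ of length less than $1/4$, and $r_i,\rho_k\in(1,1.004)$. For $a=(k,i)$ put
\[
   Z_a=y_k+z_i/\rho_k\qquad\text{and}\qquad\varrho_a=\rho_kr_i.
\]
We call the set of indices with a given $k$ a \emph{cluster}. A generic choice has the following properties.
\begin{enumerate}[(i)]
\item The functions $r^{-2}z^\gamma$ ($|\gamma|\leq2$) and $r^{-4}$ are linearly independent on any $m-1$ of the points $(z_i,r_i)$. So are the functions $\rho^{-4}y^\gamma$ ($|\gamma|\leq1$) and $\rho^{-5}$ on any $m-1$ of the points $(y_k,\rho_k)$.
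\item The points $Z_a$ are distinct.
\item The numbers $R^2(\varrho_a,\varrho_b,\varrho_c)$ are distinct for distinct unordered triples of indices, with repetitions allowed.
\end{enumerate}
Only (iii) needs an explanation. For a triangle with sides $\e^{u_1},\e^{u_2},\e^{u_3}$, and with $\bar u$ the mean of the $u_j$,
\[
   \log R^2=-\log3+2\bar u+\tfrac43\sum(u_j-\bar u)^2+O(|u|^3).
\]
Substitute $u=\log\rho_k+\log r_i$. The linear term determines which $k$ and which $i$ occur in the triple, and the quadratic term determines how they are paired. So distinct triples give distinct analytic functions of $(\rho,r)$.

Let $\Theta\in C_c^\infty(\R)$ equal $1$ near $0$, and let $N$ be a large even integer. Define
\begin{gather*}
   g_{ab}(E)=\varrho_a^d\,G_{ab}^{(N)}(E/\varrho_a^2),\\
   G_{ab}(E)=-\vartheta^{-N-2}\e^{\vartheta E}\,\Theta\big(E-R^2(1,1,\varrho_b/\varrho_a)\big).
\end{gather*}
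Take the support of $\Theta$ so small that $\operatorname{supp}g_{ab}\subset(0.32,0.35)$, and that the rescaled support of $G_{ab}$ contains only one of the numbers in (iii). Then fix $\delta$ as in Lemma~\ref{Le:model}. We take it so small that the shells
\[
   S_a=\{||\xi|/\varrho_a-1|\leq\delta\}
\]
are disjoint and lie in $\{0.99<|\xi|<1.01\}$. By Lemma~\ref{Le:threshold} we can also require the following.
\begin{enumerate}[(iv)]
\item For frequencies near these shells, $T_3^{g_{ab}}$ couples only the triple $(S_a,S_a,S_b)$, and the cut-off $\Theta$ equals $1$ on the corresponding triangles. This holds up to any given order in $h$, if $N$ is large enough.
\end{enumerate}
All these choices, apart from that of $N$, depend only on $d$.

\begin{Le}\label{Le:spot}
In \eqref{eq:lagr} take $K=K[\chi]$, and let $g$ be defined as $g_{aa}$ is, with $\varrho_a$ replaced by $1$. For each $x\in M$ there is a pair of packets $\Psi(x;h)=(v,\phi)$ at $x$ with leading term $\Psi^0$, such that the frequencies of $v$ lie in the shell, $\nabla\mathcal L(\Psi)=O(h^3)$ and
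\[
   \Lambda(x;h):=\mathcal L(\Psi)=\Lambda_0+h^2I_V(x)+h^4J_V(x)+O(h^6).
\]
Here $\Lambda_0$ is a constant, $J_V$ is smooth and
\begin{equation}\label{eq:I}
   I_V=\alpha V+\beta\operatorname{Scal},
\end{equation}
where $\beta$ is a constant which does not depend on $N$.
\end{Le}
\begin{proof}
By naturality, $\nabla\mathcal L(\Psi^0)$ has no term of order $h$, and its term of order $h^2$ is even in $y$. The kernel of $\mathsf H$ consists of odd functions. So this term is removed by a unique even correction $h^2\Psi^2$, which is again natural. Put $\Psi=\Psi^0+h^2\Psi^2$. The equation $v=K\phi+O(h^3)$ confines the frequencies of $v$ to the shell.

The coefficients of $\Lambda$ are $O(d)$-invariant polynomials. Those of odd weight vanish, and those of weight two are combinations of $V$ and the scalar curvature. The coefficient of $h^2$ is obtained by evaluating the second order term of $\mathcal L$ at $\Psi^0$. By Lemma~\ref{Le:threshold} it involves only derivatives and primitives of $g$ near $1/3$. These have the form $-\vartheta^j\e^{\vartheta E}$, whatever the value of $N$.

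It remains to find the coefficient of $V$. Adding a constant $\tau$ to $V$ amounts to replacing $g$ by $g(\cdot+h^2\tau)$. So, at leading order and for $X=1$,
\[
   \dot T_3(v,v,v)=h^2\vartheta\,T_3(v,v,v)=-2h^2\vartheta\int\chi F^2\frac{\mathrm{d}\xi}{(2\pi)^d}.
\]
In the same way $\dot{\mathbf Q}[q]=h^2\mathbf Q[4q'+2q/\mu]$, and hence the principal symbol of $\dot K$ is $h^2(4\chi'-2\chi/\mu)$. Substituting in \eqref{eq:lagr} gives \eqref{eq:alpha}.
\end{proof}

The rescaled copies are defined as follows. If $\Psi(x_a;h/\varrho_a)=(v,\phi)$, put
\[
   v_a=\varrho_a^2v,\qquad\phi_a=\varrho_a^{d-2}\phi,\qquad
   \chi_a(\mu)=\varrho_a^{4-d}\chi(\mu/\varrho_a^2).
\]
By scaling, the functional \eqref{eq:lagr} built from $g_{aa}$ and $K[\chi_a]$ has gradient $O(h^3)$ at $(v_a,\phi_a)$, and its value there is $\Lambda(x_a;h/\varrho_a)$.

For $a\neq b$ we call
\[
   \mathcal E_{ab}=\tfrac12T_3^{g_{ab}}(v_a,v_a,v_b)
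\]
the \emph{link} between $a$ and $b$. It depends on $h$, $\varrho_a$ and $\varrho_b$ only through $h/\varrho_a$ and $\varrho_b/\varrho_a$. Suppose that the points $x_a$ have coordinates $Z_a+O(h^2)$ at a frame $e$, with a natural expansion. Then
\begin{equation}\label{eq:link}
   \mathcal E_{ab}=\Phi_{ab}(|Z_a-Z_b|)+h^2E_{ab}(e)+O(h^3),
\end{equation}
where $E_{ab}$ is smooth. By Lemma~\ref{Le:threshold}, $\Phi_{ab}(r)=-\int\cos(r\xi\cdot\omega)\,W_{ab}(\xi)\dd\xi$ for any unit vector $\omega$. The function $W_{ab}\geq0$ is radial, non-zero and supported in $S_b$. Therefore
\begin{equation}\label{eq:stiff}
   \Phi_{ab}'(r)>0\qquad\forall r\in(0,1].
\end{equation}
Consider finitely many distinct points which affinely span $\R^d$. A displacement which preserves all their mutual distances to first order is an infinitesimal rigid motion. So by \eqref{eq:stiff}, the gradients of the functions $\Phi_{ab}(|Z_a-Z_b|)$ span the space of all systems of forces with zero resultant and zero torque. The same is true within each cluster.

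\section{Perturbations of the potential and generic rigidity}\label{sec:rigid}

Let $\mathcal F$ be the orthonormal frame bundle of $M$. For a function $X$ and $e\in\mathcal F$, let
\[
   j^kX(e)=(X,\nabla X,\ldots,\nabla^kX)
\]
be the list of components of its covariant derivatives in the frame $e$. We regard $j^kX$ as a map from $\mathcal F$ to a fixed Euclidean space. The function $I_V$ is given by \eqref{eq:I}.

\begin{Th}\label{Th:approx}
There exists $m_0=m_0(d)$ with the following property. Suppose that $j^3I_V$ is an immersion at $e^0\in\mathcal F$, and let $\ell^0$ be a linear functional which annihilates the range of its differential at $e^0$. Then there are potentials $V_k\to V$ in $C^\infty(M)$, and smooth functions $f_k$ decaying exponentially at $+\infty$, such that
\[
   \sup_{\|X\|_{C^{m_0}}\leq1}\Big|\Tr\big(Xf_k(H_{V_k})\big)-\ell^0\big(j^3X(e^0)\big)\Big|\longrightarrow0.
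\]
\end{Th}
\begin{proof}
Write $I=I_V$. Fix a large integer $L$ and put
\[
   \varepsilon=h^L,\qquad\eta=\varepsilon h^{-10},\qquad n=5L.
\]
Fix an even $N\geq100Ln$, so large that (iv) holds up to order $h^n$. Implicit constants may depend on $V$, $\ell^0$, $L$ and $N$. The exponent $c$ may increase from line to line, but it depends only on $d$.

\medskip
\noindent\emph{Step 1: the weights.} Our parameters are a functional $\ell=(\ell_0,\ldots,\ell_3)$ close to $\ell^0$ and small numbers $s_{ab}$, $a\neq b$. Let $\mathcal W$ be the space of those $w\in\R^m$ for which
\[
   \sum w_ir_i^{-2}=0,\qquad\sum w_ir_i^{-2}z_i=0,\qquad\sum w_ir_i^{-4}=0.
\]
By (i), the map $\mathsf m(w)=\frac12\sum w_ir_i^{-2}z_i\otimes z_i$ sends $\mathcal W$ onto the symmetric tensors. Again by (i), there are $w^1,\ldots,w^m\in\mathcal W$, depending affinely on $\ell_3$, such that
\begin{equation}\label{eq:moments}
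   \sum_k\rho_k^{-4}w^k=\sum_k\rho_k^{-5}w^k=0
   \qquad\text{and}\qquad
   \sum_k\rho_k^{-4}\,y_k\otimes\mathsf m(w^k)=\ell_3.
\end{equation}
Since any one point may be omitted in (i), the homogeneous system has a solution with no zero entries. Adding a multiple of it, we arrange that all $w_i^k\neq0$ at $\ell=\ell^0$. For $j=0,1,2$ choose also $\tilde w^j\in\R^m$, linear in $\ell_j$, with
\[
   \sum_i\tilde w_i^jr_i^{-4}=0\qquad\text{and}\qquad
   \frac1{l!}\sum_i\tilde w_i^j(\rho_1r_i)^{-2}(z_i/\rho_1)^{\otimes l}=\delta_{jl}\,\ell_j\quad(l=0,1,2).
\]
For $a=(k,i)$ define the weight
\[
   \omega_a=w_i^k+\delta_{k1}\sum_{j=0}^2h^{3-j}\tilde w_i^j.
\]
These weights stay away from zero.

For $w\in\mathcal W$, the forces $w_ir_i^{-2}\nabla I(e^0)$ applied at the points $z_i$ have zero resultant and zero torque. Let $\Phi_{ij}$ be the functions in \eqref{eq:link} for the radii $r_i,r_j$. There are then numbers $\varsigma_{ij}(w)$, linear in $w$, such that
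\begin{equation}\label{eq:balance}
   w_lr_l^{-2}\nabla I(e^0)+\nabla_{z_l}\sum_{i\neq j}\varsigma_{ij}(w)\Phi_{ij}(|z_i-z_j|)=0\qquad\forall l.
\end{equation}
Put $\varsigma_{ab}=\rho_k^{-3}\varsigma_{ij}(w^k)+s_{ab}$ if $a=(k,i)$ and $b=(k,j)$. Put $\varsigma_{ab}=s_{ab}$ if $a$ and $b$ lie in different clusters.

\medskip
\noindent\emph{Step 2: the test function.} We take $g=g_1+\Gamma g_2+g_3$, where
\[
   g_1=\sum_a\omega_ag_{aa}+h^3\sum_{a\neq b}\varsigma_{ab}\,g_{ab}.
\]
Note that $q_{g_1}(\mu)=0$ for $\mu\leq1.28$. The other two terms serve to control $q=q_g$ on $[0,5]$.

Let $G\geq0$ be supported in $[0.28,0.29]$ and equal to $\e^{-1/(E-0.28)}$ just to the right of $0.28$. Integration by parts in \eqref{eq:abel} shows that $q_{G^{(N)}}>0$ for $\mu>1.16$. Let $G_*$ be supported in $[0.28,0.31]$, with $G_*^{(N+3)}>0$ on $(0.28,0.3]$. Then $q_{G_*^{(N)}}>0$ on $(1.12,1.2]$. Put $g_2=(G+\epsilon G_*)^{(N)}$. By Sard's theorem, we can fix a small $\epsilon>0$ for which $q_{g_2}$ has the following shape. It vanishes for $\mu\leq1.12$, it is positive and increasing just beyond $1.12$, it is positive on $[1.2,5]$, and it has finitely many zeros in between, all simple. Fix $\Gamma>0$ so large that $q_{g_1}+\Gamma q_{g_2}\geq1$ on $[1.2,5]$ for all our parameters.

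Let $\varpi$ be a smooth function equal to $\mu^N$ near $0$, to $\omega_a$ near $\operatorname{supp}\chi_a$, and to $1$ for $\mu\geq1.1$. We require that its positive zeros be simple, that it be independent of $h$ and of the parameters near them, and that it depend smoothly on the $\omega_a$. Let $\bar\chi=\sum\chi_a$. Using \eqref{eq:abelinv} and a fixed cut-off, define $g_3$ by
\[
   q_{g_3}=h^{10}\varpi\,\frac{\eta}{\bar\chi+\eta}\qquad\text{on }[0,5].
\]
Every derivative of the last fraction is $O(\eta^{-\kappa})$, so $h^{-9}g_3$ is bounded in $C_c^\infty$. In expansions we treat $h^{-9}g_3$ as one more bounded parameter. Finally, $g=O(E^{N+2})$ at $0$, and
\begin{equation}\label{eq:qshell}
   q=\frac{\varepsilon\,\omega_a}{\chi_a+\eta}\qquad\text{near }\operatorname{supp}\chi_a.
\end{equation}

\medskip
\noindent\emph{Step 3: a critical point.} Consider \eqref{eq:lagr} with this $g$ and with $K=\sum_a\omega_a^{-1}K[\chi_a]$. Let $e$ be a frame close to $e^0$, and let $\zeta=(\zeta_a)$ be a list of small vectors. Let $e_k$ be the parallel translate of $e$ along the geodesic to $\exp(hey_k)$. Place the copy $a=(k,i)$ at
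\[
   x_a=\exp\big(he_k(z_i/\rho_k+\zeta_a)\big).
\]
Put $v=\sum v_a$ and $\Psi_{\mathrm{app}}=(v,-\frac12\mathsf C(v,v))$. By (iv), at frequencies near $S_a$ the second component equals $\omega_a\phi_a+O(h^3)$. Hence $\nabla\mathcal L(\Psi_{\mathrm{app}})=O(h^3)$.

Again by (iv), at leading order the operator $1+K_0B$ does not couple different shells. By Lemma~\ref{Le:model}, the kernel $\mathcal K$ of the leading Hessian is therefore spanned by the $\zeta$-derivatives of the leading term of $\Psi_{\mathrm{app}}$. Solving one order at a time, orthogonally to $\mathcal K$, we obtain a pair of packets $\Psi=\Psi_{\mathrm{app}}+O(h^3)$ with
\begin{equation}\label{eq:LS}
   \nabla\mathcal L(\Psi)\in\mathcal K+O(h^n).
\end{equation}
It depends smoothly on $e$, $\zeta$, $\tau$ and the parameters. Here $g$ is held fixed when $e$, $\zeta$ and $\tau$ vary.

Let $\mathcal R=\mathcal L(\Psi)$. A change of order $h^3$ in $\Psi_{\mathrm{app}}$ alters $\mathcal L$ by $O(h^6)$. Moreover, when the frequencies of $v$ lie in the shells, $\mathcal L$ does not depend on the part of $\phi$ outside them. Therefore
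\begin{equation}\label{eq:reduced}
   \mathcal R=\sum_a\omega_a\Lambda(x_a;h/\varrho_a)+h^3\sum_{a\neq b}\varsigma_{ab}\,\mathcal E_{ab}+O(h^6).
\end{equation}
This holds together with the first derivatives in $(e,\zeta,\tau)$.

Set $\zeta=0$ and $\hbar=h/\rho_k$. By Lemma~\ref{Le:spot}, \eqref{eq:link} and Taylor's formula, the terms of \eqref{eq:reduced} which contain $w^k$ add up to
\[
   \text{const}+\hbar^4\,\mathsf m(w^k)\cdot\nabla^2I(e_k)+\hbar^5E(w^k;e_k)+O(h^6).
\]
The function $E$ is linear in its first argument and is the same for all clusters. Constants are independent of $e$ and $\tau$. Now
\[
   \nabla^2I(e_k)=\nabla^2I(e)+h\nabla_{y_k}\nabla^2I(e)+O(h^2).
\]
When we sum over $k$, the first two conditions in \eqref{eq:moments} remove $\nabla^2I(e)$ and $E$, and the third produces $h^5\ell_3(\nabla^3I)$. The terms containing $\tilde w^j$ give $h^5\ell_j(\nabla^jI)$, up to a constant and $O(h^6)$. Hence
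\begin{equation}\label{eq:external}
   \mathcal R|_{\zeta=0}=\text{const}+h^5\Big(\ell\big(j^3I(e)\big)+\sum s_{ab}E_{ab}(e)\Big)+O(h^6).
\end{equation}
On the other hand, at $e=e^0$ and $\zeta=0$, \eqref{eq:balance} gives
\begin{equation}\label{eq:internal}
   \nabla_\zeta\mathcal R=h^3\sum s_{ab}\nabla_Z\Phi_{ab}(|Z_a-Z_b|)+O(h^4).
\end{equation}

Let $\Pi$ be the orthogonal projection onto the systems of forces at the $Z_a$ with zero resultant and zero torque. Consider the continuous map
\[
   (s,\ell)\longmapsto\big(h^{-3}\Pi\nabla_\zeta\mathcal R,\ h^{-5}\mathrm{d}_e\mathcal R\big)\big|_{e=e^0,\ \zeta=0}.
\]
By \eqref{eq:external} and \eqref{eq:internal}, it is within $O(h)$ of a linear map which vanishes at $(0,\ell^0)$. This linear map is onto. Indeed its first component depends only on $s$ and is onto by \eqref{eq:stiff}, while its second component is onto as a function of $\ell$, because $j^3I$ is an immersion at $e^0$. By Brouwer's theorem, the map has a zero with
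\[
   s=O(h)\qquad\text{and}\qquad\ell=\ell^0+O(h).
\]
Fix these parameters.

Moving the base point of $e$ with velocity of order $h$, or rotating $e$, displaces the $Z_a$ by a rigid motion at leading order. Together with the displacements in the range of $\Pi$, these variations give derivatives $\Psi'$ whose leading terms span $\mathcal K$. For all of them $\langle\nabla\mathcal L(\Psi),\Psi'\rangle=0$. So \eqref{eq:LS} improves to $\nabla\mathcal L(\Psi)=O(h^n)$. After a change of size $O(h^n)$ in $\Psi=(v,\phi)$, we may assume that $v$ is the image of a packet under $K$ and that
\begin{equation}\label{eq:critical}
   \phi=-\tfrac12\mathsf C(v,v),\qquad v=K\phi+O(h^n).
\end{equation}
Since $\Psi$ is critical, $\dot{\mathcal R}=\dot{\mathcal L}(\Psi)+O(h^n)$. Also $\dot I=\alpha X$. Thus for every fixed smooth $X$, \eqref{eq:external} yields
\begin{equation}\label{eq:response}
   \tfrac16\dot T_3(v,v,v)-\tfrac12\langle\dot K\phi,\phi\rangle
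   =\alpha h^5\ell^0\big(j^3X(e^0)\big)+O(h^6).
\end{equation}

\medskip
\noindent\emph{Step 4: division by $Q$.} Let $\mathcal B$ be the ball of radius $\sqrt h$ about the base point of $e^0$. We claim that for arbitrarily small $h$ there are $u$ and $\phi^\flat$ such that
\begin{equation}\label{eq:division}
   Qu=\varepsilon(\phi-\phi^\flat)+O(h^n),\qquad u-v=O(\varepsilon h^{-c}),\qquad\phi^\flat=O(\varepsilon h^{-1}),
\end{equation}
and $\phi^\flat=O(h^n)$ outside $\mathcal B$. These bounds are in the supremum norm, and the one for $u-v$ holds also for the derivatives $(h\nabla)^k(u-v)$.

The frequencies of $\phi$ satisfy $|\xi|\leq2.02$. We split its coefficients $\phi^j$, $j<n$, by a partition of unity in $\mu=|\xi|^2$, and solve for each piece separately. By Lemma~\ref{Le:quadratic} we may replace $Q$ by $\mathbf Q[q]$.

\emph{Near the shells.} Let $\phi^\sharp$ be this piece. By \eqref{eq:qshell}, the parametrix of $\varepsilon^{-1}Q$ near $S_a$ is $\omega_a^{-1}$ times the operator of Lemma~\ref{Le:inverse} for $\chi_a$. Call this parametrix $K_\eta$ and put $u'=K_\eta\phi^\sharp$. The symbols involved, with all their derivatives, are bounded by a fixed power of $1/\eta$. So a finite truncation gives an error $O(h^n)$. Lemma~\ref{Le:inverse} and \eqref{eq:critical} show that $u'-v=O(\eta^{1-\kappa})=O(\varepsilon h^{-11})$. The symbol of $\dot QK_\eta$ is $O(\varepsilon\eta^{-\kappa})$, and $K_\eta\dot QK_\eta=-\varepsilon\dot K_\eta$ microlocally. Therefore
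\begin{equation}\label{eq:Qdot}
   \dot Qu'=O(\varepsilon h^{-1}),\qquad
   \langle\dot Qu',u'\rangle=-\varepsilon\langle\dot K\phi,\phi\rangle+O(\varepsilon^2h^{-11}).
\end{equation}

\emph{Near zero.} Take $X=(hy)^\gamma$ near the base point. By \eqref{eq:dot},
\[
   h^{2+|\gamma|}\langle\mathsf C(v,v),y^\gamma\rangle=\langle\dot Qv,v\rangle+O(h^\infty).
\]
Compare the expansions of both sides for fixed $g$. By Lemma~\ref{Le:quadratic}, the coefficients on the right, up to order $h^{2N}$, are integrals over the shells. Each integrand is a derivative of $q$, times two derivatives of Fourier transforms of coefficients of $v$, times a bounded function. By \eqref{eq:qshell} and Lemma~\ref{Le:inverse}, it is at most
\[
   C\varepsilon(\bar\chi+\eta)^{-1-\kappa}\bar\chi^{2-2\kappa}\leq C\varepsilon.
\]
So for $j<n$ the moments of $\phi^j$ of order less than $2N-n$ are $O(\varepsilon)$. By Taylor's formula, for $|\xi|\leq1$,
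\[
   |\partial^\gamma\hat\phi^j(\xi)|\leq C_\gamma\big(\varepsilon+|\xi|^{2N-n}\big)|\xi|^{-|\gamma|}.
\]
Put $\nu=\varepsilon^{1/2N}$, so that $\nu^{-n}\leq h^{-1/200}$. Let $\phi^\flat$ be the piece with $|\xi|\leq2\nu$. It is $O(\varepsilon h^{-1})$ and it decays rapidly on the scale $|y|\sim1/\nu$, as required.

Decompose the rest of a neighbourhood of zero dyadically. A piece with $|\xi|\asymp\nu'\geq\nu$ is $O(h^{-1}\nu'^{2N})$. On it $q=h^{10}|\xi|^{2N}$, and the $j$th term of the symbol of $\mathbf Q[q]$ is smaller by a factor $O((h\nu^{-4})^j)$. The elliptic parametrix therefore gives a contribution $O(\varepsilon h^{-c})$ to $u$.

\emph{Near a simple zero.} Let $\mu_*$ be one of the simple zeros of $\varpi$ or $q_{g_2}$. Near it, $q$ equals $h^{10}\varpi$ or $\Gamma q_{g_2}+h^{10}$, independently of the parameters. So microlocally $h^{-10}Q$ or $Q$ agrees with a selfadjoint operator
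\[
   \mathcal A(h)=\tilde q(-h^2\Delta)+h\mathcal A_1(h).
\]
Here $\tilde q$ is constant at infinity and has $\mu_*$ as its only zero. The operator $\mathcal A_1$ is pseudodifferential, smooth in $h$, and cut off on both sides by a compactly supported function of $-h^2\Delta$. We have
\[
   h\partial_h\mathcal A=2(\mu\tilde q')(-h^2\Delta)+O(h).
\]
An eigenfunction with small eigenvalue is concentrated where $-h^2\Delta$ is close to $\mu_*$. So the small eigenvalues all move in one direction as $h$ varies, with speed at least $1/(Ch)$. For $h\in[h_0/2,h_0]$ only $O(h_0^{-d})$ eigenvalues are involved. Hence $\|\mathcal A(h)^{-1}\|\leq h^{-d-1}$ outside a subset of this interval of measure $O(h_0^2)$. We take $h$ outside these finitely many exceptional sets. By ellipticity, $\mathcal A^{-1}$ preserves functions microlocalised near $\mu_*$. With the Sobolev embedding, this piece contributes $O(\varepsilon h^{-c})$.

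\emph{Elsewhere.} On the rest of $[0,5]$ we have $|q|\geq h^{10}/C$ and $|q^{(l)}|\leq Ch^{-\kappa}|q|$. Near $\mu=1.12$ the second bound follows from $|q_{g_2}^{(l)}|\leq Cq_{g_2}^{1-\kappa}$, which is Kolmogorov's interpolation inequality on $(-\infty,\mu]$ for a monotone function. The elliptic parametrix again contributes $O(\varepsilon h^{-c})$.

This proves \eqref{eq:division}, and also shows that $u-u'=O(\varepsilon h^{-c})$.

\medskip
\noindent\emph{Step 5: conclusion.} Put $V_h=V+\varepsilon h^{-2}u$. Then $V_h\to V$ in $C^{L-3}(M)$. Consider the functional
\[
   \mathcal D(X)=\partial_\tau T(\varepsilon u+\tau h^2X)\big|_{\tau=0}=h^2\Tr\big(Xf'(h^2H_{V_h})\big).
\]
By Lemma~\ref{Le:dyson},
\begin{equation}\label{eq:taylor}
   \mathcal D(X)=\sum_{k=0}^3\frac{\varepsilon^k}{k!}T_{k+1}(u,\ldots,u,h^2X)+O(\varepsilon^4h^{-d})\|X\|_\infty.
\end{equation}
We use this formula in two ways.

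First insert \eqref{eq:critical}, \eqref{eq:division} and Lemma~\ref{Le:local}(b). The terms containing $\phi$ cancel, and we are left with
\[
   h^{-2}\mathcal D(X)=-\varepsilon^2\langle\phi^\flat,X\rangle+\varepsilon^2T_3(v,u-v,X)
   +\frac{\varepsilon^3}6T_4(v,v,v,X)+O(\varepsilon^4h^{-c})\|X\|_\infty.
\]
By Lemma~\ref{Le:dyson} and Lemma~\ref{Le:local}(c),
\begin{equation}\label{eq:concentration}
   |\mathcal D(X)|\leq C\varepsilon^3h^{-c}\Big(\sup_{\mathcal B}|X|+\varepsilon\|X\|_\infty\Big).
\end{equation}

Second, let $X$ be a fixed smooth function and rewrite \eqref{eq:taylor} by means of \eqref{eq:dot}. The terms $k=0,1$ are negligible, by Lemma~\ref{Le:local}(b). By \eqref{eq:Qdot} and \eqref{eq:response},
\begin{equation}\label{eq:value}
\begin{aligned}
   \mathcal D(X)&=\frac{\varepsilon^2}2\langle\dot Qu,u\rangle+\frac{\varepsilon^3}6\dot T_3(v,v,v)+O(\varepsilon^4h^{-c})\\
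   &=\varepsilon^3\Big(\alpha h^5\ell^0\big(j^3X(e^0)\big)+O(h^6)+O(\varepsilon h^{-c})\Big).
\end{aligned}
\end{equation}

Take $c$ to be an integer, $m_0=2c+12$ and $L\geq c+6$. Given $\|X\|_{C^{m_0}}\leq1$, write $X$ as its cut-off Taylor polynomial of degree $m_0-1$ plus a remainder. The first part lies in a bounded subset of a fixed finite-dimensional space, where \eqref{eq:value} applies uniformly. The remainder is $O(h^{c+6})$ on $\mathcal B$, and we apply \eqref{eq:concentration} to it. Thus
\[
   (\alpha\varepsilon^3h^5)^{-1}\mathcal D(X)=\ell^0\big(j^3X(e^0)\big)+O(h).
\]
Since $L$ is arbitrarily large, a diagonal choice of $L$ and $h$ completes the proof.
\end{proof}

\begin{Rm}
The construction needs acute triangles of frequencies, and these do not exist for $d=1$. The inequality $\alpha\neq0$ has a simple meaning. A constant potential shifts the quadratic threshold $|\xi|^2/4$ and the cubic threshold $|\xi|^2/3$ by the same amount, and no change of $|\xi|$ can undo both shifts.
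\end{Rm}

The immersion hypothesis holds generically, in the following two forms.

\begin{Le}\label{Le:generic}
\begin{enumerate}[(a)]
\item For each $e\in\mathcal F$, the set $\mathcal U_e$ of potentials such that $j^2I_V$ is an immersion at $e$ is open and dense in $C^\infty(M)$.
\item Let $k_0=d(d+1)$. The set $\mathcal U$ of potentials such that $j^{k_0}I_V$ is an immersion on all of $\mathcal F$ is open and dense in $C^\infty(M)$.
\end{enumerate}
\end{Le}
\begin{proof}
Both sets are clearly open. Since $\alpha\neq0$, we may perturb $I=I_V$ freely.

For (a), suppose that $\nabla^2I(e)$ is diagonal with distinct entries. Rotations of the frame then move its off-diagonal entries arbitrarily, and fix the diagonal ones to first order. Horizontal displacements move the diagonal entries by the matrix $(\nabla_i\nabla_j\nabla_jI)_{ij}$, which can be made invertible. So some maximal minor of the differential is a non-zero polynomial in the Taylor coefficients of $I$. Density follows.

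For (b), let $\mathsf t$ be a unit tangent vector to $\mathcal F$. The linear map $W\mapsto\mathsf t(j^{k_0}W)$ has rank at least $k_0$. To see this, test it on powers of a linear function in normal coordinates. If $\mathsf t$ has a non-zero horizontal part, take a linear function which does not annihilate that part. If $\mathsf t$ is vertical, take one which the corresponding infinitesimal rotation does not annihilate. In both cases the images form a triangular system.

Let $\mathcal X$ be a finite-dimensional space of functions which realises every $(k_0+1)$-jet at every point. The vectors $\mathsf t$ form a manifold of dimension $k_0-1$. So the pairs $(W,\mathsf t)$ with $W\in\mathcal X$ and $\mathsf t(j^{k_0}(I+W))=0$ lie in countably many submanifolds of dimension less than $\dim\mathcal X$. Their projection to $\mathcal X$ has measure zero.
\end{proof}

We can now state the main result.

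\begin{Th}\label{Th:main}
Let $M$ be a closed connected Riemannian manifold of dimension $d\geq2$. There is a residual set $\mathcal G\subset C^\infty(M;\R)$ with the following property. For $V\in\mathcal G$ the spectrum of $H_V$ is simple, and a function $X\in C^\infty(M;\R)$ satisfies
\[
   \int_MX\psi_j^2=0\qquad\qquad\forall j\in\mathbb N
\]
if and only if $X=YV$ for a Killing field $Y$.
\end{Th}
\begin{proof}
For $V\in\mathcal U_e$, let $\pi_V$ be the orthogonal projection onto the annihilator of the range of $\mathrm{d}(j^3I_V)$ at $e$. It depends continuously on $V$. Given a functional $\ell$ and $k\in\mathbb N$, let $\mathcal U_{e,\ell,k}$ consist of those $V\in\mathcal U_e$ for which
\[
   \sup_{\|X\|_{C^{m_0}}\leq1}\Big|\Tr\big(Xf(H_V)\big)-(\pi_V\ell)\big(j^3X(e)\big)\Big|<\frac1k
\]
for some smooth exponentially decaying $f$. This set is open, because $V\mapsto f(H_V)$ is continuous in trace norm. It is dense by Theorem~\ref{Th:approx} and Lemma~\ref{Le:generic}(a). Let $e$ run over a countable dense subset of $\mathcal F$, $\ell$ over a basis and $k$ over $\mathbb N$. Define $\mathcal G$ as the intersection of all these sets with $\mathcal U$ and with the residual set of potentials with simple spectrum \cite{Albert,Uhlenbeck}.

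Let $V\in\mathcal G$ and $I=I_V$. If $X=YV$, then \eqref{eq:lin} holds because isometries preserve the eigenvalues.

Conversely, assume \eqref{eq:lin}. Then $\Tr(Xf(H_V))=0$ for all $f$. So $j^3X(e)$ lies in the range of $\mathrm{d}(j^3I)$ at every frame $e$ of our countable set. Let $\mathcal F_0$ be the set where $j^2I$ is an immersion. It is open, dense and $O(d)$-invariant. By continuity, there is a unique smooth vector field $\hat Y$ on $\mathcal F_0$ with
\[
   \hat Y(j^3I)=j^3X.
\]
By uniqueness, $\hat Y$ is $O(d)$-invariant.

Let $\mathsf B_1,\ldots,\mathsf B_d$ be the standard horizontal fields on $\mathcal F$. For any function $W$, the derivative $\mathsf B_i(j^2W)$ is a fixed selection of the components of $j^3W$. Hence $\hat Y\mathsf B_i(j^2I)=\mathsf B_i(j^2X)=\mathsf B_i\hat Y(j^2I)$. Since $j^2I$ is an immersion,
\[
   [\hat Y,\mathsf B_i]=0\qquad\text{on }\mathcal F_0.
\]
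Applying the $\mathsf B_i$ repeatedly now gives $\hat Y(j^{k_0}I)=j^{k_0}X$ on $\mathcal F_0$. But $j^{k_0}I$ is an immersion everywhere, so this equation extends $\hat Y$ smoothly to all of $\mathcal F$.

The extension is $O(d)$-invariant and commutes with the $\mathsf B_i$, so it preserves the canonical form. It is therefore the lift of a Killing field $Y$ \cite[Chapter~VI]{KN}. As $Y$ annihilates the scalar curvature, $X=YI=\alpha YV$.
\end{proof}

\begin{Co}\label{Co:finite}
Let $V\in\mathcal G$. The weak$^*$ closure of the span of the $\psi_j^2$ in $\mathcal D'(M)$ is the annihilator of the functions $YV$, $Y$ Killing. Moreover, let $\mathcal X\subset C^\infty(M;\R)$ be a finite-dimensional space containing no non-zero function of this form. Then there exists $J\in\mathbb N$ such that
\[
   X\longmapsto\big(\lambda_1(V+X),\ldots,\lambda_J(V+X)\big)
\]
is a smooth embedding of a neighbourhood of $0$ in $\mathcal X$.
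\end{Co}
\begin{proof}
The first statement follows from Theorem~\ref{Th:main} and the Hahn-Banach theorem. For the second, the functionals $X\mapsto\int X\psi_j^2$ have no common non-zero null vector in $\mathcal X$. Hence finitely many of them have none, and the differential of the map is injective at $0$.
\end{proof}

\begin{Co}\label{Co:analytic}
Let $V\in\mathcal G$. Let $V_\tau(x)$ be a jointly smooth family of potentials with $V_0=V$, all isospectral to $V$. Then there is an analytic curve of isometries $\varphi_\tau$ such that $V_\tau\circ\varphi_\tau-V$ vanishes to infinite order at $\tau=0$. If in addition $\tau\mapsto V_\tau\in L^2(M)$ is real analytic, then $V_\tau\circ\varphi_\tau=V$ for all small $\tau$. In the absence of this last hypothesis, the curve $\varphi_\tau$ is only claimed to be smooth.
\end{Co}
\begin{proof}
The isometries form a compact Lie group, which acts analytically on each eigenspace of $\Delta$. The map $Y\mapsto YV$ is injective on Killing fields, because $V\in\mathcal U$. Choose a finite rank spectral projection $\Pi_1$ of $\Delta$ which is injective on the functions $YV$. Let $\Pi_0$ be the orthogonal projection onto the space of the functions $\Pi_1YV$. By the implicit function theorem, there is a smooth curve $\varphi_\tau$ through the identity with
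\[
   \Pi_0(V_\tau\circ\varphi_\tau-V)=0.
\]
This curve is analytic if $V_\tau$ is.

Suppose that $V_\tau\circ\varphi_\tau-V=\tau^kX+O(\tau^{k+1})$. The eigenvalues are constant, so $X$ satisfies \eqref{eq:lin}. By Theorem~\ref{Th:main}, $X=YV$. Since $\Pi_0X=0$, we get $X=0$. Hence the difference vanishes to infinite order. In the analytic case, its pairing with each eigenfunction of $\Delta$ is analytic in $\tau$ on a fixed interval, so it vanishes identically there.
\end{proof}

\end{document}
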